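\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bE}{\mathbf E}
\newcommand{\bK}{\mathbf K}
\newcommand{\sw}{\mathsf w}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
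\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Convergence to normal forms of integrable hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a hierarchy of commuting polynomial evolution equations on the circle, generated by a homogeneous Lenard recursion. Under conditions on the linearization at zero, we prove that one analytic change of variables, defined near the origin of a Sobolev space, puts the whole hierarchy in normal form. We use no Hamiltonian structure, no spectral theory and no hypothesis on the formal normal form, and resonances are allowed. As a consequence, the Drinfeld--Sokolov hierarchy of every simple Lie algebra has Birkhoff coordinates near the origin, and small real periodic solutions of every Gelfand--Dickey equation are global and almost periodic in time. The proof extracts periodic flows from the generating series of the hierarchy and estimates them by moving the wave numbers into the complex plane.
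\end{abstract}

\maketitle

\section{Introduction}

Commuting analytic vector fields with a common zero can be brought to Poincar\'e normal form by a single formal change of variables. The main question of the local theory is whether this can be done by a convergent one. In finite dimension, integrability is a sufficient reason for convergence. This was shown by Vey \cite{Vey} and Ito \cite{Ito} for Hamiltonian systems, and by Stolovitch \cite{Sto} for families with a completely integrable formal normal form and a small divisor condition. Zung \cite{Zung1,Zung2} allowed arbitrary resonances, and explained convergence by the existence of an analytic torus action.

For PDEs on the circle, convergent normal forms, or Birkhoff coordinates, have been constructed one equation at a time from the spectral theory of a Lax operator. We refer to \cite{KP} for KdV, to \cite{GrK,KT} for NLS, to \cite{GeK} for Benjamin--Ono, and to \cite{Bad} for a recent construction. General theorems were proved near an equilibrium by Kuksin and Perelman \cite{KuP} and by Bambusi and Stolovitch \cite{BS}; see also \cite{BMP} for regions away from the equilibrium. They start from a family of analytic integrals or vector fields, one for each pair of modes, which satisfies summability estimates. In the applications of \cite{KuP,BS} this family again comes from spectral theory.

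An integrable PDE usually comes with a different kind of data, namely a \emph{hierarchy}: a sequence of commuting differential polynomial vector fields produced by a recursion, as in Magri \cite{Magri} and Dickey \cite{Dickey}. These fields are unbounded and their orders tend to infinity. Each of them involves all the Fourier modes already at the linear level, and their generating series diverges in general. The introduction of \cite{BS} names such hierarchies as the objects one would like to normalize, and sets them aside as too algebraic for the method. Hierarchies have been normalized up to finite order, see e.g.\ \cite{BG}, and the cancellation of small divisors in integrable PDEs was stressed by Dubrovin \cite{Dub}.

The purpose of this paper is to show that the algebraic data suffice for convergence. We assume that the fields commute and that their generating series is obtained from a linear differential system with a parameter, as in the Lenard--Magri scheme. Apart from homogeneity, the remaining assumptions concern finitely many matrices computed at $u=0$. Theorem \ref{main} then gives an analytic transformation which normalizes all the fields, all their local symmetries and all their conservation laws. It is canonical when the hierarchy is Hamiltonian for a constant Poisson operator. In contrast with \cite{BS}, nothing is assumed about the formal normal form. The theorem therefore covers resonant systems, such as the matrix NLS equations, and non-Hamiltonian ones.

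Our main application is Theorem \ref{DS}, which gives Birkhoff coordinates near the origin for the Drinfeld--Sokolov hierarchy of any simple Lie algebra. For $\mathfrak{sl}_r$ this is the Gelfand--Dickey hierarchy. The case $r=2$ is KdV, and the spectral theory for $r=3$ goes back to McKean \cite{McK}. We know of no published construction of Birkhoff coordinates for $r\geq4$ or for the other Lie algebras.

The proof rests on two observations. The first is that locality produces periodic flows. For generic complex wave numbers there are no resonances, so the hierarchy is linearized by a formal series with rational symbols. This series is singular at integer wave numbers, but the residues of the generating series are not. Their linear parts have locally constant integer eigenvalues. Their flows are thus periodic at generic wave numbers and, by continuity, on the circle. The second observation is that the Lenard recursion bounds these residues. The recursion contains divisors which vanish on the circle. In degree $d$ we shift all the wave numbers by a complex number of size $1/d$ and apply the maximum principle. The total loss is $d^d/d!$, which is only exponential.

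Several of our tools are classical. The symbolic calculus is that of Gelfand and Dickey \cite{GD}; see \cite{SW} for its use in the study of symmetries. Formal linearizations with singular symbols appear in Rosales \cite{Ros} and in Zakharov and Schulman \cite{ZS}. Taking residues is suggested by the contour integrals for the KdV actions \cite{FM}. The passage from a torus action to a normal form follows Zung, and uses the averaging of Bochner \cite{Boc} and the path method of Moser \cite{Mos}.

Our results are local, and we do not optimize the Sobolev exponent. We leave open whether commutativity alone, without a recursion, implies convergence.

\section{Main results}

\subsection{Lenard series}

Let $\mathbb T=\R/2\pi\Z$, $D=-\im\partial_x$ and $u=(u^1,\dots,u^N)$. Let $\cA$ be the algebra of complex polynomials in the variables $D^ju^a$. We give $u^a$ an integer \emph{weight} $w_a\geq1$, and we give weight one to $D$ and to a parameter $\lambda$. Unless otherwise stated, \emph{degree} means degree in $u$. A \emph{local field of order} $m\geq0$ is a vector $K\in\cA^N$ whose component $K^a$ is homogeneous of weight $w_a+m$. The bracket of two fields is $[K,K']=dK'\cdot K-dK\cdot K'$. The phase spaces are
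\[
\cH^s=\prod_{a=1}^NH^{s-w_a}(\mathbb T,\C),
\]
with norm $\|\cdot\|_s$. For $s\geq\max w_a+1$, a local field of order $m$ is a continuous polynomial map from $\cH^{s+m}$ to $\cH^s$. We denote by $(\cdot)_-$ the part of a series containing the negative powers of $\lambda$.

\begin{definition}\label{lenard}
Let $X(\lambda)=\sum_{m\geq0}\lambda^{-m-1}K_m$, where $K_m$ is a local field of order $m$, possibly zero. We call $X$ a \emph{Lenard series} if
\begin{equation}\label{len}
P\xi=0,\qquad X=(\lambda^{-1}Q\xi)_-
\end{equation}
for some $\xi\in\cA((\lambda^{-1}))^p$ and some matrix differential operators $P$, $Q$, of sizes $p\times p$ and $N\times p$ and with coefficients in $\cA[\lambda]$, such that:
\begin{itemize}
\item[(L1)] There are integers $t_j\geq0$ and $t'_j$ for which $\xi^j$, $P_{j'j}$ and $Q_{aj}$ are homogeneous of weights $t_j$, $t'_{j'}-t_j$ and $w_a-t_j$ respectively.
\item[(L2)] The symbol $P_0(\lambda,k)$ of $P$ at $u=0$ has a determinant which is not identically zero. For some finite set $\Gamma\subset\C$, the matrix
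$\prod_{\gamma\in\Gamma}(k-\gamma\lambda)\,P_0(\lambda,k)^{-1}$ is polynomial.
\end{itemize}
\end{definition}

\begin{remark}
In Magri's scheme $P=J_2-\lambda^hJ_1$ is a pencil of Poisson operators and $Q=\lambda J_1$. For KdV one has $w_1=2$, $t_1=0$,
\[
P=\partial_x^3+4u\partial_x+2u_x-4\lambda^2\partial_x,\qquad Q=\lambda\partial_x,\qquad P_0=-\im k(k^2+4\lambda^2).
\]
The definition does not require any Poisson property. If $X$ is a Lenard series, so is $aX(b\lambda)$ for $a,b\in\C^*$.
\end{remark}

By (L1), the part $\xi_0$ of $\xi$ which does not depend on $u$ has components $\xi_0^j=\mathrm{const}\cdot\lambda^{t_j}$. The symbol of the linear part of $\xi$ is thus $P_0^{-1}$ applied to a polynomial. Hence, at $k=1$, the symbol of the linear part of $X$ is a rational function of $\lambda$ with simple poles, and it vanishes at infinity. Set $k^{\sw}=\operatorname{diag}(k^{w_a})$. By homogeneity, the symbol for $k\neq0$ is
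\begin{equation}\label{lin}
X_1(\lambda,k)=k^{\sw}\sum_{\rho}\frac{C_\rho}{\lambda-\rho k}\,k^{-\sw},
\end{equation}
with constant matrices $C_\rho$. We call $\rho$ a \emph{pole} of $X$ if $C_\rho\neq0$. Every nonzero pole equals $1/\gamma$ for some $\gamma\in\Gamma$.

\subsection{Normal forms}

Consider finitely many Lenard series $X^\ell=\sum_m\lambda^{-m-1}K^\ell_m$, with matrices $C^\ell_\rho$. The family $\bK=\{K^\ell_m\}$ is called a \emph{hierarchy} if its members commute. In that case the matrices $C_\rho^\ell$ commute too. A \emph{symmetry} is a local field which commutes with $\bK$. A \emph{conservation law} is a functional $H=\int g\,dx$, $g\in\cA$, such that $dH\cdot K^\ell_m=0$ for all $\ell,m$.

\begin{definition}\label{adm}
The hierarchy is \emph{admissible} if:
\begin{itemize}
\item[(a)] the matrices $C^\ell_\rho$ are diagonalizable;
\item[(b)] the matrices $C^\ell_\rho$ with $\rho\neq0$ have no common nonzero null vector;
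\item[(c)] whenever $\rho$ is a real pole of $X^\ell$, both $\rho$ and the eigenvalues of $C^\ell_\rho$ are integers.
\end{itemize}
\end{definition}

Condition (b) says that every component is dispersive. Condition (c) excludes small divisors; after a rescaling of $X^\ell$ it is a commensurability condition.

Let $\cI$ be the set of pairs $\nu=(\ell,n)$ with $n\in\Z\setminus\{0\}$. We define $E^\nu$ as the Fourier multiplier with symbol
\begin{equation}\label{E}
E^{\nu}(k)=k^{\sw}C^\ell_{n/k}\,k^{-\sw}\quad(k\neq0),\qquad E^\nu(0)=0.
\end{equation}
It is the residue of \eqref{lin} at $\lambda=n$, and it acts on finitely many modes. Let $M$ be a matrix diagonalizing all the $C^\ell_\rho$. We use the linear coordinates
\[
\hat u(0),\qquad (z_{k,a})_{a}=M^{-1}k^{-\sw}\hat u(k)\quad(k\neq0).
\]
The norm $\|u\|_s^2$ is equivalent to $|\hat u(0)|^2+\sum|k|^{2s}|z_{k,a}|^2$. In these coordinates the family $\bE=\{E^\nu\}$ is diagonal, with integer eigenvalues. For $\theta\in\R^{\cI}$ put $E_\theta=\sum\theta_\nu E^\nu$. The operators $e^{\im E_\theta}$ are uniformly bounded on $\cH^s$, and they define an action of the torus $(\R/2\pi\Z)^{\cI}$.

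\begin{definition}
A vector field or a function is in \emph{normal form} if it is invariant under all the operators $e^{\im E_\theta}$.
\end{definition}

If all the poles are real, then for $m\geq1$ the linear part of $K^\ell_m$ acts on functions of zero mean as $\sum_nn^mE^{\ell,n}$, so this is the usual notion of Poincar\'e normal form. Nonreal poles can be made real by adding rescaled series to the family, as we do in Section \ref{secDS}.

Let $J$ be a skew-adjoint matrix differential operator with constant coefficients, whose symbol $J(k)$ is invertible for all integers $k\neq0$. A field is \emph{Hamiltonian} if it equals $J\nabla H$ with $H=\int g\,dx$, $g\in\cA$. The \emph{leaves} of $J$ are the translates of
\[
\cH^s_0=\{u\in\cH^s:\ \hat u(0)\in\operatorname{Ran}J(0)\}.
\]
For large $s$ they carry the continuous, weakly nondegenerate form $\Omega(v,v')=\int J^{-1}v\cdot v'\,dx$. A map is \emph{canonical} if it preserves each leaf and the form $\Omega$. Finally we set $\bar F(u)=\overline{F(\bar u)}$, and we call $F$ \emph{real} if $\bar F=F$.

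We can now state our main theorem.

\begin{theorem}\label{main}
Let $\bK$ be an admissible hierarchy, generated by finitely many Lenard series. There exist $s_0$ and a power series $\cT(u)=u+O(u^2)$ which, for every $s\geq s_0$, defines an analytic diffeomorphism between neighbourhoods of the origin in $\cH^s$, and which has the following properties.
\begin{itemize}
\item[i.] For every symmetry $K$, and in particular for every member of $\bK$, the field $\cT_*K$ is in normal form. If $K$ has order $m$, then $\cT_*K$ is analytic from a neighbourhood of the origin in $\cH^{s+m}$ to $\cH^s$.
\item[ii.] For every conservation law $H$, the function $H\circ\cT^{-1}$ is in normal form, on the spaces $\cH^s$ on which $H$ is continuous.
\item[iii.] If the members of $\bK$ are Hamiltonian for an operator $J$ as above, then $\cT$ can be chosen canonical.
\item[iv.] Assume that all the $\bar K^\ell_m$ are symmetries, that all the $\im E^\nu$ are real and, in case iii, that $J$ is real. Then $\cT$ can moreover be chosen real.
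\end{itemize}
\end{theorem}

The following case gives Birkhoff coordinates. We say that $\bE$ is \emph{nonresonant} if the coordinates $z_{k,a}$ can be arranged in pairs $(z_j,z_{-j})$, $j\geq1$, in such a way that the nonzero members of $\bE$ are, up to signs and repetitions, exactly the fields $z_j\partial_{z_j}-z_{-j}\partial_{z_{-j}}$.

\begin{corollary}\label{birk}
Assume that the hypotheses of Theorem \ref{main}.iii hold with $J=\eta\partial_x$, where $\eta$ is a constant invertible symmetric matrix, and that $\bE$ is nonresonant. Then $\Omega=\sum\Omega_j\,dz_j\wedge dz_{-j}$ with nonzero constants $\Omega_j$. For every conservation law $H$, the function $H\circ\cT^{-1}$ depends only on the mean $\hat u(0)$ and on the actions $I_j=z_jz_{-j}$.

Assume also the hypotheses of iv, and let $H$ be a real conservation law such that $K=J\nabla H$ is a local field. If $s$ is large, then for every sufficiently small real $u_0\in\cH^s$ the problem $u_t=K(u)$, $u(0)=u_0$, has a unique real solution in $C(\R,\cH^s)$. This solution is almost periodic in time with values in $\cH^s$, and $\sup_t\|u(t)\|_s\leq C\|u_0\|_s$.
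\end{corollary}

\begin{proof}
The torus preserves $\Omega$ (see Section \ref{can}), so $\Omega$ couples $z_j$ only to $z_{-j}$. A monomial is invariant exactly when it contains $z_j$ and $z_{-j}$ to the same power for each $j$. This proves the first part.

Let $m$ be the order of $K$, and let $s\geq s_0+m$ be so large that $H$ is continuous on $\cH^s$. Since $\cT$ is canonical, in the new variables the mean is constant and the equation reads
\[
\dot z_{\pm j}=\pm\omega_j\,z_{\pm j},\qquad \omega_j=\Omega_j^{-1}\partial_{I_j}(H\circ\cT^{-1}).
\]
So the $I_j$ and the $\omega_j$ are constant in time. Since the $\im E^\nu$ are real, on real functions $z_{-j}$ is a fixed nonzero multiple of $\bar z_j$. The new equation is real, so $\omega_j$ is purely imaginary whenever $z_j\neq0$.

The only possible solution is therefore $z_{\pm j}(t)=e^{\pm t\omega_j}z_{\pm j}(0)$. This curve stays in a small ball of $\cH^s$. It is a uniform limit of quasi-periodic curves, so it is continuous and almost periodic. It satisfies the equation in each coordinate, hence in $\cH^{s-m}$. Applying $\cT^{-1}$ proves existence and the stated properties. Uniqueness follows by applying $\cT$ to any other solution, which by continuity and conservation of the $|z_j|$ cannot leave the domain of $\cT$.
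\end{proof}

\subsection{The Drinfeld--Sokolov hierarchies}\label{secDS}

Let $\fg$ be a complex simple Lie algebra of rank $N$ and Coxeter number $h$, with the real structure defined by a Chevalley basis. Let $\fg=\bigoplus_{|j|<h}\fg_j$ be the principal grading, and put $\fh=\fg_0$, $\fn=\bigoplus_{j>0}\fg_j$ and $\fb=\fh\oplus\fn$. Let $f\in\fg_{-1}$ be the sum of the negative simple root vectors and $e\in\fg_{h-1}$ the highest root vector. The element $\Lambda=f+e$ is regular semisimple \cite{Kos}, and we denote its centralizer by $\ft$. Let $\lambda^{\rm gr}$ be the automorphism which acts on $\fg_j$ as $\lambda^j$.

Fix a real graded complement $V$ of $[f,\fn]$ in $\fb$. The unknown $u$ takes values in $V$, and its components in $\fg_j$ have weight $j+1$. Put
\[
\cL=\partial_x+f+u+\lambda^he .
\]
We recall the following facts from \cite{DS}.
\begin{itemize}
\item For each $y\in\ft$ there is a series $R_y\in\fg\otimes\cA((\lambda^{-1}))$, linear in $y$, with $[\cL,R_y]=0$. Its components in $\fg_j$ have weight $h-1+j$, and its part independent of $u$ is $R^0=\lambda^{h-1}\lambda^{\rm gr}y$.
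\item Every $\fb$-valued function $b$ has a unique decomposition $b=\cN b+[\partial_x+f+u,\phi]$, with $\cN b$ valued in $V$ and $\phi$ valued in $\fn$. Here $\cN$ is a homogeneous differential operator with coefficients in $\cA$.
\item The Drinfeld--Sokolov hierarchy is the span of the coefficients of the series
\[
X_y=\big(\cN[e,R_y]\big)_-,\qquad y\in\ft .
\]
It is spanned by real fields. Its members commute and are Hamiltonian for a real Poisson operator $J_1$, called the first structure. Their Hamiltonians are conserved by all the members.
\item For $\fg=\mathfrak{sl}_r$ and a suitable $V$ one obtains the Gelfand--Dickey equations
\begin{equation}\label{GDeq}
\partial_tL=[(L^{m/r})_+,L],\qquad L=\partial_x^r+u^2\partial_x^{r-2}+\dots+u^r,
\end{equation}
where we label the components by their weights.
\end{itemize}

\begin{theorem}\label{DS}
For every complex simple Lie algebra $\fg$ and every sufficiently large $s$, the Drinfeld--Sokolov hierarchy has analytic Birkhoff coordinates in a neighbourhood of the origin of $\cH^s$. They are canonical for $J_1$, and in these coordinates every Hamiltonian of the hierarchy is a function of the actions $z_jz_{-j}$ and of $N$ Casimirs.

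For all $r\geq2$ and $m\geq1$, and $s$ large, small real data in $\cH^s$ generate unique global solutions of \eqref{GDeq} in $C(\R,\cH^s)$. They are almost periodic in time and satisfy $\sup_t\|u(t)\|_s\leq C\|u(0)\|_s$.
\end{theorem}

\begin{proof}
\emph{The Lenard property.} Take $\xi=R_y$, $P=\ad\cL$ and $Q=\lambda\,\cN\ad e$. Then (L1) holds with $t=h-1+j\geq0$ and $t'=t+1$ on $\fg_j$. Moreover
\[
P_0=\im k+\ad(f+\lambda^he)=\lambda^{\rm gr}(\im k+\lambda\ad\Lambda)\lambda^{-\rm gr}.
\]
Since $\ad\Lambda$ is semisimple, the polynomial matrix $\ad(f+\lambda^he)$ is annihilated by $\prod_\mu(\,\cdot-\mu\lambda)$, where $\mu$ runs over the distinct eigenvalues of $\ad\Lambda$. So $\prod_\mu(\im k+\mu\lambda)P_0^{-1}$ is polynomial, which is (L2).

\emph{The linear part.} Fix $k\neq0$ and let $\fm_k=(\im k+\ad f)\fn$. Then $\fb=V\oplus\fm_k=\fh\oplus\fm_k$, and at $u=0$ the symbol of $\cN$ is the projection onto $V$ along $\fm_k$. For $b\in\fb$ put $\mathcal R(b)=-P_0^{-1}[b,R^0]$. Up to polynomials in $\lambda$, the linear part of $X_y$ maps $b\in V$ to the class of $[e,\mathcal R(b)]$ modulo $\fm_k$.

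If $b\in\fm_k$, then $b=P_0\phi$ with $\phi\in\fn$, because $[e,\fn]=0$. In that case $\mathcal R(b)=-[\phi,R^0]$ is a polynomial in $\lambda$. We can therefore compute on $\fb/\fm_k$ and use $\fh$ in place of $V$.

Let $v\in\fh$ and $\mathcal R=\mathcal R(v)$. Using subscripts for components in the grading, the $\fb$-component of $P_0\mathcal R=-[v,R^0]$ is
\[
\lambda^h[e,\mathcal R]+(\im k+\ad f)\mathcal R_{\fn}+\im k\,\mathcal R_{\fh}=-[v,R^0_{\fn}].
\]
The right hand side is divisible by $\lambda^h$. So $[e,\mathcal R]$ equals $-\im k\lambda^{-h}\mathcal R_\fh$ modulo $\fm_k$ and polynomials in $\lambda$. Let $\pi$ be the projection onto $\fh$, and let $v_\alpha$ be the components of $v$ in the root spaces of $\ft$. Since $\pi[v,y]=0$, the linear part of $X_y$ is conjugate to
\[
v\longmapsto\frac{\im k}{\lambda}\,\pi(\im k+\lambda\ad\Lambda)^{-1}[v,y]
=\sum_\alpha\frac{\alpha(y)}{\lambda-\rho_\alpha k}\,\pi v_\alpha,
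\qquad \rho_\alpha=\frac{-\im}{\alpha(\Lambda)}.
\]
Let $\sigma=\zeta^{\rm gr}$ with $\zeta=e^{2\pi\im/h}$. Its fixed space is $\fh$, and $\sigma\Lambda=\zeta^{-1}\Lambda$. Hence it permutes the $Nh$ roots of $\ft$ in $N$ orbits $O$ of length $h$. Summing the images of a root vector under the powers of $\sigma$, we obtain a basis $(v_O)$ of $\fh$. It satisfies $\pi(v_O)_\alpha=v_O/h$ for $\alpha\in O$. Thus $v_O$ is an eigenvector of the linear part, with eigenvalue
\begin{equation}\label{eig}
\frac1h\sum_{\beta\in O}\frac{\beta(y)}{\lambda-\rho_\beta k}.
\end{equation}

\emph{Admissibility.} For each orbit $O$ choose $\alpha\in O$. By Lemma \ref{roots} there is $y\in\ft$ such that $\alpha(y)=h$, and $\beta(y)=0$ for all roots $\beta\neq\pm\alpha$ with $\rho_\beta/\rho_\alpha$ real. Put $X^O(\lambda)=\rho_\alpha X_y(\rho_\alpha\lambda)$. By \eqref{eig}, the real poles of $X^O$ are $1$ and $-1$. The matrix $C_1^O$ is the projection onto $v_O$, and $-C^O_{-1}$ is the projection onto $v_{-O}$. So the series $X^O$ generate an admissible hierarchy. The family $\bE$ is nonresonant, with pairs $(z_{k,O},z_{-k,-O})$.

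\emph{Conclusion.} By Lemma \ref{darboux}, a real polynomial change of variables turns $J_1$ into $\eta\partial_x$. This change and its inverse preserve the weights. So it is an analytic diffeomorphism of $\cH^s$, it maps Lenard series to Lenard series, and it conjugates all the $C_\rho$ by one matrix. Corollary \ref{birk} now gives the first statement.

For $\mathfrak{sl}_r$, the eigenvalues of $\Lambda$ are the roots of unity $\zeta^j$. The roots $\alpha_{jj'}$ of $\ft$ are indexed by ordered pairs of them, and the orbits are labelled by $j-j'$ modulo $r$. Complex conjugation sends $\alpha_{jj'}$ to $\alpha_{-j,-j'}$, hence $O$ to $-O$. It also sends $\fm_k$ to $\fm_{-k}$. It therefore exchanges the modes $(k,O)$ and $(-k,-O)$, so the $\im E^\nu$ are real. The fields $\bar K^O_m$ belong to the Drinfeld--Sokolov hierarchy and are thus symmetries. The second part of Corollary \ref{birk} applies.
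\end{proof}

\subsection{A resonant example and a non-Hamiltonian example}

Let $\Pi=\operatorname{diag}(1_q,0_{q'})$, and let $u$ be a block off-diagonal matrix with blocks $u_+$, $u_-$ of weight one. The matrix NLS hierarchy \cite{FK} is generated by $X=[\Pi,R]$, where $R=\Pi+O(\lambda^{-1})$ is the homogeneous series solving $DR=[\lambda\Pi+u,R]$. This is a Lenard series with $\xi=R$, $t_j=0$, $Q=\lambda\ad\Pi$ and $\Gamma=\{0,\pm1\}$. Its linear part acts on $u_\pm$ as $\pm(\lambda\mp k)^{-1}$, so it is admissible. Theorem \ref{main} gives analytic canonical coordinates in which all the Hamiltonians are invariant under each rotation
\[
\big(\hat u_+(n),\hat u_-(-n)\big)\longmapsto\big(e^{\im\theta}\hat u_+(n),e^{-\im\theta}\hat u_-(-n)\big),\qquad n\neq0.
\]
For $qq'>1$, which includes the Manakov system, this is a convergent resonant normal form. It lies outside the setting of \cite{KuP,BS}, where each rotation acts on one pair of coordinates.

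For the Burgers hierarchy take $w_1=1$, $\xi=\sum_{m\geq0}\lambda^{-m}(D+u)^m1$, $P=D(D+u-\lambda)$ and $Q=D$. Then $K_2=D^2u+D(u^2)$ and $X_1=(\lambda-k)^{-1}-\lambda^{-1}$, so $E^n=z_n\partial_{z_n}$. The normal form is $\dot z_n=\omega_n(\hat u(0))z_n$, in agreement with the Cole--Hopf transformation.

\section{Proof of the main theorem}

\subsection{The cohomological equation for rational symbols}

By a \emph{formal map}, or formal vector field, we mean a series $F=\sum_{d\geq1}F_d$ with
\[
F_d(u)=\sum_{k\in\Z^d}F_d(k)[\hat u(k_1),\dots,\hat u(k_d)]\,e^{\im(k_1+\dots+k_d)x}.
\]
The \emph{symbol} $F_d(k)$ is a $d$-linear map with entries $F_d(k)^a_{b_1\dots b_d}$. We take it symmetric under permutations of the pairs $(k_j,b_j)$. Local fields have polynomial symbols.

For a nonempty set $S\subset\{1,\dots,d\}$ write $k_S=\sum_{j\in S}k_j$. The symbol of a composition or of a bracket at $k$ is a finite sum of products of symbols, each evaluated at a point $(k_{S_1},\dots,k_{S_l})$ with disjoint sets $S_i$. So these operations, and the inversion of maps tangent to the identity, also make sense for symbols which are rational on $\C^d$, or meromorphic near $\Z^d$. We call a formal map \emph{regular} if its symbols are holomorphic near $\Z^d$. An identity between regular maps which holds at generic points near $\Z^d$ holds on $\Z^d$ by continuity.

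\begin{lemma}\label{rat}
There is a unique formal map $T=\id+O(u^2)$ with rational symbols such that $K^\ell_m=T_*A^\ell_m$ for all $\ell,m$, where $A^\ell_m$ is the linear part of $K^\ell_m$. It also conjugates every symmetry to its linear part.
\end{lemma}

\begin{proof}
After conjugation by $k^{\sw}M$, the symbol of $A^\ell_m$ is diagonal. Its entries are $\omega^\ell_{m,a}k^m$, where $\omega^\ell_{m,a}=\sum_\rho\rho^mc^\ell_{\rho,a}$ and $c^\ell_{\rho,a}$ is the $a$-th eigenvalue of $C^\ell_\rho$. The bracket with $A^\ell_m$ multiplies the entry $(a;b_1,\dots,b_d)$ of a symbol by
\[
\Delta^\ell_m(k)=\sum_{j}\omega^\ell_{m,b_j}k_j^m-\omega^\ell_{m,a}(k_1+\dots+k_d)^m .
\]
By Definition \ref{adm}(b) and a Vandermonde determinant, for each $a$ there are $\ell$ and $m\geq2$ with $\omega^\ell_{m,a}\neq0$. For $d\geq2$ the corresponding polynomial $\Delta^\ell_m$ contains mixed monomials and is not zero. Hence no nonzero rational symbol of degree $d\geq2$ commutes with all the $A^\ell_m$.

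Suppose that the nonlinear terms of degree less than $d$ have been removed, and let $F^\ell_m$ be the terms of degree $d$. Commutativity gives, entry by entry,
\[
\Delta^\ell_mF^{\ell'}_{m'}=\Delta^{\ell'}_{m'}F^\ell_m .
\]
Dividing by a nonzero $\Delta^\ell_m$, we find a unique rational $U$ with $[A^\ell_m,U]=F^\ell_m$ for all $\ell,m$. The substitution $u\mapsto u+U(u)$ removes the terms of degree $d$. This constructs $T$ by induction.

If $T'$ is another solution, the lowest nonlinear term of $T^{-1}\circ T'$ commutes with all the $A^\ell_m$ and must vanish. The same holds for the lowest nonlinear term of $(T^{-1})_*K$ when $K$ is a symmetry.
\end{proof}

\begin{lemma}\label{poles}
The symbol $X^\ell_d(\lambda,k)$ is the expansion at $\lambda=\infty$ of a rational function of $(\lambda,k)$. This function is holomorphic wherever $\lambda\neq\rho k_S$ for all poles $\rho$ of $X^\ell$ and all $S$.
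\end{lemma}

\begin{proof}
The field $T_*A=(dT\cdot A)\circ T^{-1}$ is linear in $A$, and its symbol involves that of $A$ only at the points $k_S$. So Lemma \ref{rat} and \eqref{lin} give
\begin{equation}\label{pf}
X^\ell_d(\lambda,k)=\sum_{S,\rho}\frac{\alpha_{S,\rho}(k)}{\lambda-\rho k_S},
\end{equation}
with rational functions $\alpha_{S,\rho}$. Multiply by $\prod_{S,\rho}(\lambda-\rho k_S)$. The right hand side becomes a polynomial in $\lambda$. The left hand side becomes a Laurent series in $\lambda^{-1}$ whose coefficients are polynomials in $k$, because the $K^\ell_m$ are local. The product is therefore a polynomial in $(\lambda,k)$.
\end{proof}

\subsection{Periodic flows}

Fix $0<r_0\leq1/2$ smaller than $|\operatorname{Im}\rho|$ for all nonreal poles $\rho$. By Definition \ref{adm}(c), for an integer $n\neq0$ the disc $|\lambda-n|\leq r_0$ meets the sets $\rho\Z$ at most at its centre. For $\nu=(\ell,n)$ and $k$ near $\Z^d$ define
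\begin{equation}\label{res}
X^\nu_d(k)=\frac1{2\pi\im}\oint_{\mathcal C_n}X^\ell_d(\lambda,k)\,d\lambda ,
\end{equation}
where $\mathcal C_n$ is any circle of centre $n$ and radius at most $r_0$. By Lemma \ref{poles}, $X^\nu$ is a regular formal vector field. Near a point $k^0\in\Z^d$ its symbol is the sum of those $\alpha_{S,\rho}$ for which $\rho k^0_S=n$. In particular
\begin{equation}\label{supp}
X^\nu_d=0\ \text{ near }k^0\in\Z^d,\quad\text{unless } n=\rho k^0_S\text{ for some $S$ and some pole }\rho.
\end{equation}
The linear part of $X^\nu$ is $E^\nu$, extended near each integer $k^0\neq0$ by $k^{\sw}C^\ell_{n/k^0}k^{-\sw}$ and near $0$ by zero. These extensions commute, and they are diagonalizable with \emph{locally constant} integer eigenvalues. Taking residues in $X^\ell=T_*X^\ell_1$, we get the identity of meromorphic symbols
\begin{equation}\label{conj}
X^\nu=T_*E^\nu .
\end{equation}
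For $\theta\in\R^\cI$ let $X_\theta=\sum\theta_\nu X^\nu$. By \eqref{supp} this sum is finite near each lattice point. Let $\Theta_\theta$ be the formal time one flow of $\im X_\theta$.

\begin{lemma}\label{torus}
The maps $\Theta_\theta$ satisfy $\Theta_{\theta+\theta'}=\Theta_\theta\circ\Theta_{\theta'}$, and $\Theta_\theta=\id$ for $\theta\in(2\pi\Z)^\cI$. At each lattice point, their symbols are continuous functions of finitely many $\theta_\nu$. They preserve all symmetries and all conservation laws. Under the hypotheses of Theorem \ref{main}.iv they are real.
\end{lemma}

\begin{proof}
The symbols of the flow are found, by induction on the degree, from linear differential equations in time. Their coefficients are holomorphic in $k$ near the lattice, and involve finitely many $\theta_\nu$. So $\Theta_\theta$ is regular and depends on $\theta$ as stated. At generic $k$, \eqref{conj} shows that $T\circ e^{\im tE_\theta}\circ T^{-1}$ solves the same equations. Hence at generic $k$
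\[
\Theta_\theta=T\circ e^{\im E_\theta}\circ T^{-1}.
\]
The group law and the periodicity hold for the right hand side, since the eigenvalues of the $E^\nu$ are integers on a whole neighbourhood of $\Z$. By continuity they hold on the lattice.

Let $K$ be a symmetry. At a lattice point, the symbol of $[K,X^\ell(\lambda)]$ is a rational function of $\lambda$ whose expansion at infinity is zero. It vanishes identically, and so do its residues. Thus $[K,X^\nu]=0$, and $\Theta_\theta$ preserves $K$. The same argument gives $dH\cdot X^\nu=0$ for a conservation law $H$.

On symbols, conjugation is given by $\bar F_d(k)=\overline{F_d(-\bar k)}$. If the $\bar K^\ell_m$ are symmetries, then $T$ linearizes them. So $\bar T$ linearizes the $K^\ell_m$, and $\bar T=T$ by uniqueness. If $\im E^\nu$ is real, so is its extension, because a germ of the form $k^{\sw}Ck^{-\sw}$ at $k^0\neq0$ is determined by its value at $k^0$. Then $\im X^\nu$ is real by \eqref{conj}.
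\end{proof}

\subsection{Estimate of the residues}

So far the recursion has been used only through \eqref{lin}. We now use it to bound the symbols. Put $\jp k=2+|k|$, so that a nonempty sum of such quantities is at most their product. The constants $C$ below do not depend on $d$, $k$ or $\nu$.

\begin{proposition}\label{est}
There are $C$ and $\tau$ such that, for all $\nu\in\cI$ and all $k\in\Z^d$ with $|k_1|=\max_j|k_j|$,
\begin{equation}\label{bound}
\big|X^\nu_d(k)^a_{b_1\dots b_d}\big|\leq C^d\,\jp{k_1}^{w_a-w_{b_1}}\prod_{j\geq2}\jp{k_j}^\tau .
\end{equation}
\end{proposition}

\begin{proof}
For $d=1$ this follows from \eqref{E}, so let $d\geq2$. We omit the index $\ell$, and we may assume $0\in\Gamma$.

The number of points of $\bigcup_{\gamma\in\Gamma\setminus\{0\}}\gamma^{-1}\Z$ in a disc of radius one is bounded. So we can choose the radius of $\mathcal C_n$ in $[r_0/2,r_0]$ in such a way that
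\begin{equation}\label{away}
\operatorname{dist}(\gamma\lambda,\Z)\geq2\delta\qquad\text{for }\lambda\in\mathcal C_n,\ \gamma\in\Gamma\setminus\{0\},
\end{equation}
with $0<\delta\leq1/2$ independent of $n$. By \eqref{supp} we need only consider those $n$ for which
\begin{equation}\label{size}
\tfrac12\leq|\lambda|\leq C\sum_j\jp{k_j}\qquad\text{on }\mathcal C_n .
\end{equation}
Let $Y_d$ be the symbol of degree $d$ of $\lambda^{-1}Q\xi$. It differs from $X_d$ by a polynomial, so it can replace $X_d$ in \eqref{res}. It is enough to prove \eqref{bound} for $Y_d(\lambda,k)$ with $\lambda\in\mathcal C_n$.

\smallskip
\emph{Step 1: solving the recursion.} Write $P=P_0-W$, where the coefficients of $W$ vanish at $u=0$, and put $G(m)=P_0(\lambda,m)^{-1}$. The equation $P_0\xi=W\xi$ determines the symbols of $\xi$ from $\xi_0$, by induction on the degree, as rational functions. It follows that $Y_d$ is the average, over all orderings of $\{1,\dots,d\}$, of a sum of at most $2^d$ terms
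\begin{equation}\label{chain}
\lambda^{-1}\,Q_{B_{l+1}}\,G(m_l)W_{B_l}\cdots G(m_1)W_{B_1}\,\xi_0 .
\end{equation}
Here the ordered set is cut into consecutive blocks $B_1,\dots,B_{l+1}$, of which only the last may be empty. We have set $m_i=k_{B_1\cup\dots\cup B_i}$ and $m_0=0$. The factor $W_{B_i}$ is the symbol of the part of $W$ of degree $|B_i|$. It is a polynomial in $\lambda$, $m_{i-1}$ and the $k_j$ with $j\in B_i$, and it vanishes if $|B_i|$ exceeds a fixed number. The factor $Q_{B_{l+1}}$ is defined in the same way.

\smallskip
\emph{Step 2: the complex shift.} The terms \eqref{chain} can be singular at integer $k$, because $G(m)$ may have a pole at $m=0$. Their symmetrized sum is not. Indeed, by Lemma \ref{poles} and \eqref{away}, the function
\[
\varepsilon\longmapsto Y_d(\lambda,k_1+\varepsilon,\dots,k_d+\varepsilon)
\]
is holomorphic on the closed disc $|\varepsilon|\leq\delta/d$. By the maximum principle it suffices to bound it for $|\varepsilon|=\delta/d$.

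We therefore evaluate \eqref{chain} at the shifted wave numbers. Then $m_i\in\Z+d_i\varepsilon$, where $d_i=|B_1|+\dots+|B_i|$. By \eqref{away},
\begin{equation}\label{div}
\delta_i:=\min_{\gamma\in\Gamma}|m_i-\gamma\lambda|\geq\frac{\delta d_i}{d}.
\end{equation}
The $d_i$, $1\leq i\leq l$, are distinct elements of $\{1,\dots,d\}$. Hence
\begin{equation}\label{stir}
\prod_{i=1}^l\frac d{\delta d_i}\leq\delta^{-d}\,\frac{d^d}{d!}\leq(3/\delta)^d .
\end{equation}

\smallskip
\emph{Step 3: the effect of one block.} Put
\[
\kappa_i=|\lambda|+|m_i|,\qquad
\hat\kappa_i=\kappa_{i-1}+\sum_{j\in B_i}|k_j+\varepsilon|,\qquad
w(B_i)=\sum_{j\in B_i}w_{b_j}.
\]
Then $\hat\kappa_i\geq\kappa_{i-1}$ and, for $i\leq l$, $\hat\kappa_i\geq\kappa_i\geq1/2$. On the set $|\lambda|+|m|=1$, at most one of the factors $m-\gamma\lambda$ can be small. So (L2) and homogeneity give
\[
|G(m_i)_{jj'}|\leq C\kappa_i^{\,t_j-t'_{j'}+1}\delta_i^{-1}.
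\]
Let $v_0=\xi_0$ and $v_i=G(m_i)W_{B_i}v_{i-1}$, and put $N_i=\max_j|v_i^j|\kappa_i^{-t_j}$. Then $N_0\leq C$.

By (L1), the entry $(j',j)$ of $W_{B_i}$ is a homogeneous polynomial of total degree $t'_{j'}-t_j-w(B_i)$ in variables bounded by $\hat\kappa_i$. Since $t_j\geq0$, we also have $|v^j_{i-1}|\leq\hat\kappa_i^{\,t_j}N_{i-1}$. With $\tau_0=\max_j|t'_j|$ we obtain
\begin{equation}\label{step}
N_i\leq C\,(\hat\kappa_i/\kappa_i)^{\tau_0}\,\kappa_i^{1-w(B_i)}\,\delta_i^{-1}N_{i-1}.
\end{equation}
In the same way,
\begin{equation}\label{last}
|(Q_{B_{l+1}}v_l)^a|\leq C\,\hat\kappa_{l+1}^{\,w_a-w(B_{l+1})}N_l ,
\end{equation}
where the left hand side vanishes if the exponent is negative.

For $i\leq l$ we have $w(B_i)\geq1$, and
\[
\hat\kappa_i\leq\kappa_i+2\sum_{j\in B_i}|k_j+\varepsilon|\leq5\kappa_i\prod_{j\in B_i}\jp{k_j}.
\]
So \eqref{div} and \eqref{step} imply
\begin{equation}\label{crude}
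N_i\leq C\,\frac d{\delta d_i}\prod_{j\in B_i}\jp{k_j}^{\tau_0}\,N_{i-1}.
\end{equation}

\smallskip
\emph{Step 4: the largest wave number.} Suppose first that $\jp{k_1}\leq8\sum_{j\geq2}\jp{k_j}$. By \eqref{size}, $\hat\kappa_{l+1}\leq Cd\jp{k_1}$. So \eqref{stir}, \eqref{last} and \eqref{crude} bound the term \eqref{chain} by
\[
C^d\jp{k_1}^{w_a+\tau_0}\prod_{j\geq2}\jp{k_j}^{\tau_0}.
\]
Since $\jp{k_1}\leq8\prod_{j\geq2}\jp{k_j}$, this gives \eqref{bound} with $\tau=2\tau_0+\max_bw_b$.

Suppose now that $\jp{k_1}>8\sum_{j\geq2}\jp{k_j}$. Then all the $\hat\kappa_i$ are at most $C\jp{k_1}$. We use \eqref{crude} for the blocks among $B_1,\dots,B_l$ which do not contain the index $1$.

If $1\in B_{l+1}$, then \eqref{last} contributes at most $C\jp{k_1}^{w_a-w_{b_1}}$, and \eqref{bound} follows from \eqref{stir}.

If $1\in B_i$ with $i\leq l$, then $|m_i|\geq\jp{k_1}/2$. So $\kappa_i$ and $\hat\kappa_i$ are both comparable to $\jp{k_1}$. The contributions of \eqref{step} for this block, of \eqref{last} and of the factor $\lambda^{-1}$ are together at most
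\[
C\jp{k_1}^{w_a-w_{b_1}}\,\frac{\jp{k_1}}{|\lambda|\,\delta_i}.
\]
Either $|\gamma\lambda|\leq\jp{k_1}/4$ for all $\gamma\in\Gamma$, and then $\delta_i\geq\jp{k_1}/4$; or $|\lambda|\geq\jp{k_1}/C$. In both cases the last fraction is at most $Cd/(\delta d_i)$. Again \eqref{bound} follows from \eqref{stir}.
\end{proof}

\begin{lemma}\label{analytic}
Let $s_0\geq\tau+\max w_a+1$ and $s\geq s_0$. There is $C_s$ such that
\[
\|X_{\theta,d}(u)\|_s\leq C_s^d\,\|u\|_s^d\qquad\text{for all }d\geq1\text{ and }\theta\in[-\pi,\pi]^\cI .
\]
\end{lemma}

\begin{proof}
By \eqref{supp}, for a given $k$ at most $C2^d$ of the symbols $X^\nu_d(k)$ are nonzero. So $X_{\theta,d}$ satisfies \eqref{bound}, with a larger constant. We also have $\jp{k_1+\dots+k_d}\leq d\jp{k_1}$ when $|k_1|$ is maximal. Split the sum over $k$ according to the position of the largest wave number, and apply Young's inequality. This gives
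\[
\|X_{\theta,d}(u)\|_s\leq d^{s+1}C^d\,\|u\|_s\Big(\sum_{b}\sum_{k\in\Z}\jp k^\tau|\hat u^b(k)|\Big)^{d-1}.
\]
By the Cauchy--Schwarz inequality, the last sum is at most $C\|u\|_s$.
\end{proof}

\subsection{Averaging}

By Lemma \ref{analytic}, for $\theta\in[-\pi,\pi]^\cI$ the field $X_\theta=E_\theta+O(\|u\|_s^2)$ is analytic and bounded on a ball of $\cH^s$, uniformly in $\theta$. Hence on a smaller ball, independent of $\theta$, the time one flow of $\im X_\theta$ is defined, analytic and uniformly bounded. Its Taylor series is $\Theta_\theta$. By the Cauchy estimates,
\[
\|\Theta_{\theta,d}(u)\|_s\leq C_s^d\|u\|_s^d .
\]
Define a formal map by averaging with respect to the Haar measure of the torus:
\[
\cB=\int e^{-\im E_\theta}\circ\Theta_\theta\,d\theta .
\]
If $u$ is a trigonometric polynomial, Lemma \ref{torus} shows that $\cB_d(u)$ is an average over a finite dimensional torus. So $\|\cB_d(u)\|_s\leq C_s^d\|u\|_s^d$, and by density $\cB$ is analytic near the origin of $\cH^s$. Its linear part is the identity, so it is a local analytic diffeomorphism. By Lemma \ref{torus} and the invariance of the Haar measure,
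\begin{equation}\label{equiv}
\cB\circ\Theta_\theta=e^{\im E_\theta}\circ\cB .
\end{equation}

Let $K$ be a symmetry of order $m$. The field $\cB_*K=(d\cB\cdot K)\circ\cB^{-1}$ is analytic from a neighbourhood of the origin in $\cH^{s+m}$ to $\cH^s$, because $\cB$ is a local diffeomorphism of both spaces. Since $\Theta_\theta$ preserves $K$, \eqref{equiv} shows that the Taylor series of $\cB_*K$ is invariant under $e^{\im E_\theta}$. The same argument applies to conservation laws. This proves i and ii with $\cT=\cB$. Under the hypotheses of iv, the maps $\Theta_\theta$ and $e^{\im E_\theta}$ are real, and so is $\cB$.

\subsection{The canonical case}\label{can}

Assume that the $K^\ell_m$ are Hamiltonian, and increase $s_0$ so that $\Omega$ is continuous. Each $K=K^\ell_m$ takes values in the tangent space to the leaves, and satisfies
\[
\Omega(dK\,v,v')+\Omega(v,dK\,v')=0
\]
for $v,v'$ tangent to the leaves. These conditions are linear in $K$. As in the proof of Lemma \ref{torus}, they pass to the residues $X^\nu$. So $\Theta_\theta$ and its linear part $e^{\im E_\theta}$ are canonical, and $\cB$ preserves each leaf.

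We need a bound on the $\Omega$-adjoint of $d\cB$. From now on all differentials are restricted to $\cH^s_0$. We have
\[
\Omega\big(v,e^{-\im E_\theta}d\Theta_\theta(u)v'\big)=\Omega\big(d\Theta_\theta(u)^{-1}e^{\im E_\theta}v,v'\big).
\]
The operators $d\Theta_\theta(u)^{-1}e^{\im E_\theta}$ are analytic in $u$ and bounded on $\cH^s_0$, uniformly in $\theta$, on a small ball. We average their Taylor coefficients as in the definition of $\cB$. This yields a bounded operator $\cB^\dagger(u)$, analytic in $u$, such that
\[
\Omega(v,d\cB(u)v')=\Omega(\cB^\dagger(u)v,v'),\qquad \cB^\dagger(0)=1 .
\]
The closed form $\Omega_1=\cB_*\Omega$ on the leaves can thus be written $\Omega_1(v,v')=\Omega(Av,v')$, where
\[
A(\cB(u))=\cB^\dagger(u)^{-1}d\cB(u)^{-1}.
\]
The operator $A$ is bounded and analytic near the origin, and $A(0)=1$. By \eqref{equiv}, $\Omega_1$ is invariant under $e^{\im E_\theta}$.

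Fix a complement of $\operatorname{Ran}J(0)$ in $\C^N$, real if $J$ is real. Write $u=c+z$, with $c$ a constant function in this complement and $z\in\cH^s_0$. On the leaf through $c$, the Poincar\'e lemma gives $\Omega_1-\Omega=d\beta$, where
\[
\beta=\Omega(Z,\cdot\,),\qquad Z(c+z)=\int_0^1t\,\big(A(c+tz)-1\big)z\,dt .
\]
The time dependent field $-(1+t(A-1))^{-1}Z$, $0\leq t\leq1$, is analytic, tangent to the leaves and of size $O(\|u\|_s^2)$. Its contraction with $\Omega+t(\Omega_1-\Omega)$ is $-\beta$. Hence its time one flow $\chi$ is defined near the origin and satisfies $\chi^*\Omega_1=\Omega$. The torus acts linearly and fixes constant functions, so $\chi$ commutes with every $e^{\im E_\theta}$.

It follows that $\cT=\chi^{-1}\circ\cB$ is canonical and still satisfies i and ii. Its Taylor series does not depend on $s$. Under the hypotheses of iv, every step of the construction is real. This completes the proof of Theorem \ref{main}.\qed

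\appendix
\section{Two technical lemmas}

We use the notation of Section \ref{secDS}. Both lemmas are consequences of known results.

\begin{lemma}\label{roots}
Let $\varphi\in\R$. Up to sign, the roots $\beta$ of $\ft$ with $\beta(\Lambda)\in e^{\im\varphi}\R$ are mutually orthogonal. In particular, their values at $y\in\ft$ can be prescribed independently.
\end{lemma}

\begin{proof}
We may assume $N\geq2$. By \cite{Kos}, $\sigma$ acts on $\ft$ as a Coxeter element, and $\sigma\Lambda=e^{-2\pi\im/h}\Lambda$. Take real and imaginary parts with respect to the real form of $\ft$ on which the roots are real. Those of $\Lambda$ span the Coxeter plane. The roots in the statement are those which vanish on the nonzero vector $\operatorname{Im}(e^{-\im\varphi}\Lambda)$ of this plane.

By \cite[\S\S3.17--3.18]{Hum}, a line of the Coxeter plane which lies in a root hyperplane is conjugate under the Weyl group to one of two lines. The roots which vanish on either of these lines are, up to sign, a set of mutually orthogonal simple roots.
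\end{proof}

\begin{lemma}\label{darboux}
There is a real change of variables $u\mapsto\Psi(u)$ which transforms $J_1$ into $\eta\partial_x$, with $\eta$ constant, symmetric and invertible. Both $\Psi$ and $\Psi^{-1}$ have their $a$-th component in $\cA$, homogeneous of weight $w_a$.
\end{lemma}

\begin{proof}
The operator $J_1$ is homogeneous with respect to the weights. Expand it according to the total number of $x$-derivatives. By \cite{DLZ}, there is no term without derivatives, and the term with one derivative is the hydrodynamic bracket of the Saito metric on the orbit space of the Weyl group. The flat coordinates of this metric are weighted homogeneous polynomials, with a polynomial inverse. In these coordinates $J_1=\eta\partial_x+J'+\dots$, where the first correction $J'$ has $l+1\geq2$ derivatives. By the Jacobi identity, $J'$ is a Poisson cocycle for $\eta\partial_x$.

By the theorem of Getzler \cite{Get} and of Degiovanni, Magri and Sciacca \cite{DMS}, such a cocycle is the Lie derivative of $\eta\partial_x$ along an evolutionary vector field $U$ with $l$ derivatives. Expand $U$ in Taylor series at $u=0$, and keep in $U^a$ only the terms of weight $w_a$. By homogeneity we still have a solution, which is now polynomial.

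Since $l\geq1$, the component $U^a$ involves only unknowns of weight less than $w_a$. So the flow of $U$ is polynomial and preserves the weights. At time $1$ or $-1$ it removes $J'$, and the next correction has more derivatives. The number of derivatives in $J_1$ is bounded in terms of the weights, so the process stops after finitely many steps.
\end{proof}

\end{document}
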